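\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=red,linkcolor=red]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\C{\mathcal{C}}
\def\A{\mathcal{A}}
\def\E{\mathcal{E}}
\def\M{\mathbf{M}}
\def\one{\mathbf{1}}
\def\eps{\varepsilon}
\def\Ent{\operatorname{H}}
\def\len{\operatorname{length}}

\begin{document}

\title[Tiling with rotated lattices]{Measurable sets tile with almost no rotations of a planar lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For any planar lattice and any measurable set, the rotations of the lattice with which the set tiles, at any level, form a null set. This null set can be uncountable.
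\end{abstract}

\maketitle

\section{Introduction}

In the 1950s Steinhaus asked whether some subset of the plane meets every isometric copy of $\Z^2$ in exactly one point; see \cite{Sie}. Such a set tiles the plane when translated along any rotation of $\Z^2$. Jackson and Mauldin \cite{JM} constructed one using the axiom of choice.

The measurable version asks for a Lebesgue measurable set $E$ with this property up to null sets. Its analogue for $\Z^d$, $d\geq 3$, was answered in the negative by Kolountzakis and Wolff \cite{KW}; see also \cite{KP}, and \cite{MY} for some other lattices. In the plane, Croft \cite{Cro} and Beck \cite{Bec} showed that $E$ cannot be bounded. Kolountzakis \cite{Kol1} showed that $E$ must have a slowly decaying tail, and this was sharpened in \cite{KW} to
$$\int_E|x|^{\alpha}\,dx=\infty\quad\text{for all }\alpha>46/27.$$
The planar problem is listed as open in the recent papers \cite{GK,Lai}.

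\subsection{Simultaneous tiling} It is natural to ask how many rotations of a lattice can share a measurable tile. Kolountzakis \cite{Kol2} proved that finitely many lattices of equal covolume have a common measurable fundamental domain whenever the sum of their duals is direct. So any finite set of generic rotations is possible, while Steinhaus asks for all rotations.

The Fourier analytic results above use that $\widehat{\one_E}$ vanishes on the circles through the nonzero dual lattice points, together with estimates for the spacing of these circles. If only some rotations are available, vanishing is known only on part of each circle. If the lattice is not arithmetic, much less is known about the spacing.

We work in physical space instead, and show that no set of rotations of positive measure admits a common measurable tile. The result holds for every planar lattice and for tilings of every multiplicity. We also show that an uncountable set of rotations can have a common tile.

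\section{Main result}

We identify $\R^2$ with the complex plane, so that the unit circle $\T$ acts by rotations. We write $|\cdot|$ for Lebesgue measure, normalized on $\T$ to have total mass one. Throughout, $\Lambda\subset\R^2$ is a lattice of covolume $D$.

\subsection{Tiling angles} For a measurable set $E\subset\R^2$, let $\Theta(E)$ be the set of $\theta\in\T$ for which there is an integer $k\geq1$ with
\begin{equation}\label{tiling}
\sum_{\lambda\in\Lambda}\one_E(y-\theta\lambda)=k\quad\text{for almost every }y\in\R^2.
\end{equation}
This forces $|E|=kD$, so the level $k$ does not depend on $\theta$. For $E$ of finite measure, the $\Lambda$-periodization of $\one_{\theta^{-1}E}$ depends continuously on $\theta$ in $L^1(\R^2/\Lambda)$. Hence $\Theta(E)$ is closed.

\begin{thm}\label{main}
For every lattice $\Lambda\subset\R^2$ and every measurable set $E\subset\R^2$, the set $\Theta(E)$ has measure zero.
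\end{thm}

Some comments are in order.
\begin{enumerate}
\item The case $\Lambda=\Z^2$, $k=1$ answers the measurable Steinhaus problem in the negative. In particular the sets of \cite{JM} are not measurable.
\item ``Measure zero'' cannot be replaced by ``countable'', for any lattice. See Section \ref{example}.
\item It matters that the tile is a set. If $f\geq 0$ is a Schwartz function whose Fourier transform is supported close to the origin, then all its periodizations along $\theta\Lambda$ are constant.
\item We do not decide whether $\Theta(E)$ can have positive Hausdorff dimension, or whether \eqref{tiling} can hold for a proportion of the pairs $(y,\theta)$ arbitrarily close to one.
\end{enumerate}

Here is the idea. As $\theta$ varies, a point $x\in E$ and a vector $\lambda\in\Lambda$ trace out the circle $x+\T\lambda$. Near the origin, the circles with distant centers must spend a definite part of their length outside $E$, where they must overlap other such circles. The first step, Proposition \ref{overlap}, shows that they cannot overlap much. The second, Proposition \ref{decay}, turns this into rapid decay of the tail of $E$. A set with such a tail is then easily excluded.

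Nearly tangent circles need a separate estimate, Lemma \ref{tangent}, which belongs to the circle of ideas begun by Wolff \cite{Wol}; see also \cite{Gal}. Its proof applies a Loomis--Whitney inequality for the Heisenberg group, of the kind in \cite{FOP}, at many scales, and adds up entropies in the manner of \cite{HS}. A related mechanism underlies the converse to Pansu's theorem in \cite{DMMPR}.

Apart from textbook facts, we use the following inequality \cite{Lit}.

\begin{fact}\label{improving}
If $\sigma$ is arc length on a circle or on a compact arc of a parabola, then $\|\varphi*\sigma\|_{L^3(\R^2)}\leq C_\sigma\|\varphi\|_{L^{3/2}(\R^2)}$.
\end{fact}

\section{Proof of Theorem \ref{main}}

Suppose that $\Theta=\Theta(E)$ has positive measure. We may assume that $E$ is Borel. Put $B=B(0,1)$. After dilating both $E$ and $\Lambda$, we may also assume that
$$|E\cap B|>(k-\tfrac14)D.$$
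Implicit constants may depend on $E$ and $\Lambda$, and $\rho_0$ denotes a sufficiently large constant of this kind.

\subsection{The main propositions} For a Borel set $G$ and a bounded function $\omega\geq0$ on $\T$, put
$$h_G^{\omega}(y)=\int_{\T}\sum_{\lambda\in\Lambda\setminus\{0\}}\one_G(y-\theta\lambda)\,\omega(\theta)\,d\theta.$$
We write $h_G$ when $\omega=\one_\Theta/|\Theta|$, and $\bar h_G$ when $\omega=1$. Then
\begin{equation}\label{basic}
h_E=k-\one_E\ \text{ a.e.},\qquad h_G\leq\frac{\bar h_G}{|\Theta|},\qquad \int_{B(0,r)}h_G^\omega\lesssim r^2|G|\int_\T\omega\quad(r\geq1).
\end{equation}

\begin{prop}\label{overlap}
Let $\rho\geq\rho_0$, $G\subset E\setminus B(0,\rho)$ and $\beta>0$. If $U=\{y\in B:\beta<h_G(y)\leq2\beta\}$, then
$$\int_Uh_G\lesssim|G|\Bigl(\Bigl(\frac{|G|}{\beta^2}\Bigr)^{1/36}+\rho^{-1/2}\Bigr).$$
\end{prop}

We prove this in Section \ref{overlapsec}. To state the second proposition, put $M(r)=|E\setminus B(0,r)|$. For $0\leq\alpha\leq1$ and $\frac15\leq t_0\leq\frac12$, put
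$$\Phi(\alpha,t_0)=\min_{1/5\leq t\leq t_0}\max\Bigl(\alpha t+\frac b6,\ 3b-\frac12\Bigr),\qquad\text{where } b=\frac12-t+\alpha t.$$
For $\alpha>1$, put $\Phi(\alpha,t_0)=\infty$.

\begin{prop}\label{decay}
Suppose that $M(r)=O(r^{-\alpha})$ for some $\alpha\geq0$. Let $\frac15\leq t_0\leq\frac12$ and $0<\eps<\frac1{10}$. Then for all large $\rho$, with $r=\rho^{t_0}$,
$$M(\rho)^{1/2}\leq C\bigl(M(r)^{37/36}+M(r)r^{-1/2}+\rho^{3\eps-\Phi(\alpha,t_0)}+\rho^{-6}\bigr),$$
where $C$ does not depend on $\rho$.
\end{prop}

\subsection{Preliminaries on circles} By a \emph{circle} we mean a pair $\gamma=(x,\lambda)$ with $x\in E$, $|x|\geq\rho_0$, $\lambda\in\Lambda$ and $\bigl||\lambda|-|x|\bigr|<1$. We also write $\gamma$ for the curve $x+\T\lambda$, which meets $B$. Let $\C(G)$ be the family of circles with $x\in G$. Let $\mu$ be the measure on circles given by Lebesgue measure in $x$ and weight $1/|\lambda|$ in $\lambda$. Then $\mu(\C(G))\lesssim|G|$.

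For $y\in B$, define a measure on the circles through $y$ by
$$\pi_y(\C)=\frac1{|\Theta|}\int_\Theta\#\{\lambda:(y-\theta\lambda,\lambda)\in\C\}\,d\theta.$$
Thus $\pi_y(\C(G))=h_G(y)$ when $G\subset E\setminus B(0,\rho_0)$. With $ds$ denoting arc length on $\gamma$, we have
\begin{equation}\label{single}
d\pi_y(\gamma)\,dy\lesssim ds(y)\,d\mu(\gamma),\qquad\int_{\C(G)}\len(\gamma\cap X)\,d\mu\lesssim\int_X\bar h_G
\end{equation}
for Borel sets $X$. Let $\M$ be the measure $d\pi_y(\gamma)\,d\pi_y(\gamma^*)\,dy$ on triples $(y,\gamma,\gamma^*)$ with $y\in B$.

For a circle $\gamma=(x,\lambda)$ through $y$, put $n=(y-x)/|\lambda|$ and $\kappa=1/|\lambda|$. The signed distance to $\gamma$ is
\begin{equation}\label{distance}
D_\gamma(y+z)=|y+z-x|-|\lambda|=\frac{2n\cdot z+\kappa|z|^2}{1+|n+\kappa z|}.
\end{equation}
Given a triple $(y,\gamma,\gamma^*)$, choose the sign so that $\pm n\cdot n^*\geq0$, and put
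$$a=|n\mp n^*|,\qquad\delta=|\kappa\mp\kappa^*|,\qquad d=a+\delta,\qquad w=a^2/d.$$
So $a$ is comparable to the angle of crossing, and $\delta$ is the difference of the signed curvatures. The last expression in \eqref{distance} is odd in $(n,\kappa)$. Differentiating it in $n$ and $\kappa$ gives
\begin{equation}\label{close}
|D_\gamma(y+z)\mp D_{\gamma^*}(y+z)|\lesssim a|z|+\delta|z|^2
\end{equation}
when $|z|$ is at most half of each radius. The change of variables $(y,\theta,\theta^*)\mapsto(y-\theta\lambda,y-\theta^*\lambda^*)$ has Jacobian comparable to $a|\lambda||\lambda^*|$. Hence $a>0$ almost everywhere, and for $\varphi\geq0$,
\begin{equation}\label{pair}
\int\varphi\,d\M\lesssim\iint\sum_{y\in\gamma\cap\gamma^*\cap B}\frac{\varphi(y,\gamma,\gamma^*)}{a}\,d\mu(\gamma)\,d\mu(\gamma^*).
\end{equation}

Crossings with large $w$ are controlled by the quantity
$$\A_uG(\gamma)=\frac1u\int_{2B\cap\{|D_\gamma|\leq u\}}\bar h_G.$$

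\begin{lem}\label{transversal}
For every circle $\gamma$, every $G\subset E$ and every $u>0$,
$$\int_{\C(G)}\ \sum_{y\in\gamma\cap\gamma^*\cap B,\ w\geq u}\frac1a\ d\mu(\gamma^*)\lesssim\A_uG(\gamma).$$
\end{lem}

\begin{proof}
Suppose $w\geq u$ at $y$, and let $c>0$ be small. The arc of $\gamma^*$ of length $cu/a\leq c$ centered at $y$ lies in $2B$. On this arc, \eqref{close} gives $|D_\gamma|\lesssim cu+c^2u^2\delta/a^2\leq2cu$. Thus
$$\frac1a\lesssim\frac1u\len\bigl(\gamma^*\cap2B\cap\{|D_\gamma|\leq u\}\bigr).$$
There are at most two such points $y$, so \eqref{single} finishes the proof.
\end{proof}

Nearly tangent crossings are controlled by the next lemma, which is proved in the appendix.

\begin{lem}\label{tangent}
Let $\C_1,\C_2$ be families of circles of finite measure. Suppose that $\pi_y(\C_i)\leq\beta_i$ for $i=1,2$ and all $y$ in a set $V\subset B$. Then for all $\Delta,\ell>0$,
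\begin{multline*}
\M\{y\in V,\ \gamma\in\C_1,\ \gamma^*\in\C_2,\ \Delta\leq\delta<2\Delta,\ a\leq\ell\Delta\}\\
\lesssim\ell^{1/12}\bigl(\beta_1\beta_2\,\mu(\C_1)\mu(\C_2)\bigr)^{1/2}.
\end{multline*}
\end{lem}

We also need some smoothness. Put
$$[\varphi]^2=\iint_{3B\times3B}\frac{|\varphi(y)-\varphi(y')|^2}{|y-y'|^3}\,dy\,dy'.$$
Composition with a $1$-Lipschitz function does not increase $[\varphi]$. For $\psi\in C_c^\infty(B)$, we have $\|\psi\varphi\|_{H^{1/2}}\lesssim_\psi\|\varphi\|_{L^2(3B)}+[\varphi]$.

\begin{lem}\label{sobolev}
If $\omega$ is smooth, $R\geq1$ and $G\subset B(0,R)$, then $[h_G^\omega]\lesssim_\omega R|G|^{1/2}$.
\end{lem}

\begin{proof}
Put $G_i=G\cap\{i-1\leq|x|<i\}$ for $i\geq 1$. Only $O(i)$ vectors $\lambda$ contribute to $h^\omega_{G_i}$ on $3B$, and they have $|\lambda|\gtrsim i$. Each contributes the convolution of $\one_{G_i}$ with a measure whose Fourier transform is $O_\omega((i|\xi|)^{-1/2})$. Hence $[h^\omega_{G_i}]\lesssim_\omega(i|G_i|)^{1/2}$. Now sum over $i$ and use the Cauchy--Schwarz inequality.
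\end{proof}

The last lemma uses that most radii are spread out at scale $\rho^{-1/2}$. We write $g_u$ for the convolution of $g$ with $u^{-2}\eta(\cdot/u)$, where $\eta$ is a fixed smooth probability density supported in $B$. Recall that $\|g-g_u\|_2\lesssim u^{1/2}\|g\|_{H^{1/2}}$.

\begin{lem}\label{radii}
Let $\rho\geq\rho_0$, $N=\sqrt\rho$, $F\subset E\setminus B(0,\rho)$ and $T\geq1$. There is a family $\C'\subset\C(F)$ with $\mu(\C(F)\setminus\C')\lesssim|F|/T$ such that the following hold for $0<u\leq1$.
\begin{enumerate}
\item If $g\geq0$ is supported in $B$ and $0<\eps\leq\frac12$, then
$$\int_{\C'}\int_\gamma g_u\,ds\,d\mu\lesssim T|F|\bigl(\|g\|_2+C_\eps N^{-1/2}u^{-\eps}\|g\|_{H^{1/2}}\bigr).$$
\item If $\rho_0\leq R\leq N$ and $G\subset\{R\leq|x|<2R\}$, then
$$\int_{\C'}\A_uG\,d\mu\lesssim T|F||G|\bigl(1+N^{-1}\sqrt{R/u}\bigr).$$
\end{enumerate}
\end{lem}

\begin{proof}
Partition $\R$ into intervals $I$ of length $1/N$, and let $n_I$ be the number of $\lambda\in\Lambda$ with $|\lambda|\in I$. We claim that
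\begin{equation}\label{second}
\sum_{I\subset[s-2,s+2]}n_I^2\lesssim s^2/N\qquad(s\geq\rho).
\end{equation}
Cut the annulus $\bigl||z|-s\bigr|\leq2$ into $O(\sqrt s)$ pieces of diameter $O(\sqrt s)$. By Cauchy--Schwarz, the sum is at most $O(\sqrt s)$ times the number of pairs $(\lambda,v)\in\Lambda^2$ with $\lambda$ in the annulus, $|v|\lesssim\sqrt s$ and $\bigl||\lambda+v|-|\lambda|\bigr|\leq1/N$. There are $O(s)$ pairs with $v=0$. For $v\neq0$ we have $\bigl|2\lambda\cdot v+|v|^2\bigr|\lesssim s/N$. This confines $\lambda$ to a strip that crosses the annulus transversally and has width comparable to $s/(N|v|)\gtrsim1$. So there are $O(s/(N|v|))$ choices of $\lambda$. Summing over $v$ gives $O(s^{3/2}/N)$ pairs in all, and \eqref{second} follows.

Let $\C'$ consist of the $(x,\lambda)\in\C(F)$ for which the interval containing $|\lambda|$ has $n_I\leq T|x|/N$. By \eqref{second}, $\mu(\C(F)\setminus\C')\lesssim|F|/T$. For any $\Psi\geq0$,
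\begin{equation}\label{sampling}
\int_{\C'}\Psi(x,|\lambda|)\,d\mu\lesssim T\int_F\frac1N\sum_I\sup_{s\in I}\Psi(x,s)\,dx,
\end{equation}
where the sum is over the $O(N)$ intervals that meet $[|x|-1,|x|+1]$.

For (1), fix $x$ and let $\phi(s)$ be the integral of $g_u$ over $\{|y-x|=s\}$. The map $g_u\mapsto\phi$ is bounded on $L^2$ and on $H^1$, uniformly in $x$, and hence on $H^{1/2+\eps}$. The Sobolev inequality on each $I$ gives
$$\frac1N\sum_I\sup_I\phi\lesssim\|\phi\|_2+C_\eps N^{-1/2}\|\phi\|_{H^{1/2+\eps}}.$$
Since $\|g_u\|_{H^{1/2+\eps}}\lesssim u^{-\eps}\|g\|_{H^{1/2}}$, part (1) follows from \eqref{sampling}.

For (2), note that on $2B$ the measure $\bar h_G\,dy$ is a superposition, of total weight $O(|G|)$, of arc length measures on arcs $\Gamma$ of radius comparable to $R$. By \eqref{sampling}, it suffices to show that for each such arc, each $x\in F$ and any points $s_I\in I$,
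\begin{equation}\label{hair}
\sum_I\frac1u\len\{y\in\Gamma:\bigl||y-x|-s_I\bigr|\leq u\}\lesssim N+\sqrt{R/u}.
\end{equation}
If $u\geq1/N$, the sets in \eqref{hair} have overlap $O(uN)$, and the bound follows. Let $u<1/N$, and let $f$ be the function $|y-x|$ on $\Gamma$, parametrized by arc length. If $|f'|\geq\frac12$ throughout, every term is $O(1)$. Otherwise $|f''|$ is comparable to $1/R$ throughout, because $R\leq\sqrt\rho$. Then $\Gamma$ splits into at most two pieces on which $f$ and $|f'|$ are monotone. On each piece, the image of arc length under $f$ has a monotone density. The $O(1)$ points $s_I$ within $3/N$ of the end where this density is largest contribute $O(\sqrt{R/u})$. By monotonicity, the others contribute $O(N\len(\Gamma))=O(N)$.
\end{proof}

\subsection{The proof of Proposition \ref{decay}}

Put $F=E\setminus B(0,\rho)$. We may assume that $|F|\geq\rho^{-12}$.

\smallskip
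\noindent\emph{A lower bound.} Take $\C'$ from Lemma \ref{radii}, and put
$$V=\{y\in B:h_F(y)\leq T|F|^{1/2}\},\qquad f(y)=\one_V(y)\,\pi_y(\C').$$
Apply Proposition \ref{overlap} to the $O(\log\rho)$ dyadic ranges of $h_F$ between $T|F|^{1/2}$ and $k$. Together with \eqref{single}, this gives
$$\int_B(h_F-f)\lesssim|F|\bigl(T^{-1}+T^{-1/18}+\rho^{-1/2}\log\rho\bigr).$$
Fix $T$ so that the left side is at most $|F|/4$ for large $\rho$. From now on constants may depend on $T$. We have
\begin{equation}\label{fbounds}
\|f\|_1\lesssim|F|,\qquad\|f\|_\infty\lesssim|F|^{1/2},\qquad\|f\|_2\lesssim|F|^{3/4}.
\end{equation}

Let $\zeta>0$ be a small constant, to be fixed below. Choose $\psi\in C_c^\infty(B)$ with $0\leq\psi\leq1$, $\int\psi>(k-\frac13)D$ and $\|\psi\one_{E^c}\|_2\leq\zeta$. The Fourier transform of an absolutely continuous measure on a circle tends to zero at infinity. So Poisson summation shows that
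$$\frac1{|\Theta|}\int_\Theta\sum_{\lambda\in\Lambda}\psi(x+\theta\lambda)\,d\theta\to\frac1D\int\psi\qquad\text{as }|x|\to\infty.$$
For almost every $(x,\theta)\in E\times\Theta$, exactly $k-1$ of the points $x+\theta\lambda$ with $\lambda\neq0$ lie in $E$. Integrating over $x\in F$ gives $\int\psi\one_{E^c}h_F\geq|F|/2$ for large $\rho$. Therefore
\begin{equation}\label{lower}
\int f\psi\one_{E^c}\geq|F|/4.
\end{equation}

To bound this integral from above we use $\one_{E^c}=h_E-k+1$. Put $r_1=\rho^{1/5}$ if $\alpha\leq1$, and $r_1=r$ if $\alpha>1$. Split $E$ into
$$G_0=E\cap B(0,r_1),\qquad G_\infty=E\setminus B(0,r),$$
and the shells $G_R=E\cap\{R\leq|x|<\min(2R,r)\}$, where $R=2^jr_1<r$ and $j\geq0$. There are no shells if $\alpha>1$.

Since $\Theta$ is closed, there is a smooth $\omega\geq\one_\Theta/|\Theta|$ with $\int\omega\leq1+\zeta^2$. Put
$$g=\psi\min\bigl(1,(h^\omega_{G_0}-k+1)_+\bigr).$$
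Then
\begin{equation}\label{split}
\psi\one_{E^c}\leq g+\sum_R\psi h_{G_R}+h_{G_\infty}.
\end{equation}

\smallskip
\noindent\emph{The near part.} We have $g\leq\psi\one_{E^c}+\psi\min(1,h^\omega_{G_0}-h_{G_0})$, so $\|g\|_2\lesssim\zeta$ by \eqref{basic}. Apply Lemma \ref{sobolev} to dyadic pieces of $G_0$. This gives $\|g\|_{H^{1/2}}\leq C_\zeta\rho^{1/4-c}$ for some $c=c(\alpha)>0$, for either choice of $r_1$. Write $g=g_u+(g-g_u)$ with $u=\rho^{-10}$. Lemma \ref{radii}(1), with $c/20$ in place of $\eps$, and \eqref{fbounds} give
$$\int fg\lesssim|F|\bigl(\zeta+C_\zeta\rho^{-c/2}\bigr)+C_\zeta|F|^{3/4}\rho^{-4}.$$
The implicit constant does not depend on $\zeta$, and $|F|^{1/4}\geq\rho^{-3}$. So we can fix $\zeta$ such that $\int fg\leq|F|/16$ for large $\rho$.

\smallskip
\noindent\emph{The far part.} Fix $\beta_0>0$ so small that $\beta_0\|f\|_1\leq|F|/16$. Apply Proposition \ref{overlap} to the boundedly many dyadic ranges of $h_{G_\infty}$ between $\beta_0$ and $k$. With \eqref{fbounds}, this gives
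$$\int fh_{G_\infty}\leq\frac{|F|}{16}+C|F|^{1/2}\bigl(M(r)^{37/36}+M(r)r^{-1/2}\bigr).$$

\smallskip
\noindent\emph{The shells.} Write $G=G_R$ and $R=\rho^t$, so that $\frac15\leq t\leq t_0$. Put
$$m=R^{-\alpha},\qquad\ell=\rho^\eps mR/N=\rho^{\eps-b},\qquad u=\ell^2/R.$$
Then $|G|\lesssim m$ and $u\leq1$. Lemma \ref{radii}(2) gives
\begin{equation}\label{smoothpart}
\int_{\C'}\A_uG\,d\mu\lesssim|F|\bigl(|G|+\rho^{-\eps}\bigr).
\end{equation}
We bound $\int f\psi h_G$ in two ways.

First, $\int fh_G=\M\{y\in V,\ \gamma\in\C',\ \gamma^*\in\C(G)\}$. By \eqref{pair} and Lemma \ref{transversal}, the triples with $w\geq u$ contribute at most a constant times \eqref{smoothpart}. For all triples, $\delta$ is comparable to $1/R$. If $\ell\leq1$, the condition $w<u$ therefore implies $a\lesssim\ell/R$. By Lemma \ref{tangent}, the triples with $w<u$ contribute $O(\ell^{1/12}|F|^{3/4}m^{1/2})$. If $\ell>1$, this last bound holds for all of $\int fh_G$, by Cauchy--Schwarz.

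Second, put $\tilde g=\psi\min(k,\bar h_G/|\Theta|)$, so that $\psi h_G\leq\tilde g$. Lemma \ref{sobolev} gives $\|\tilde g\|_{H^{1/2}}\lesssim Rm^{1/2}$. Since $\int_\gamma\tilde g_u\,ds\lesssim\A_uG(\gamma)$, the integral $\int f\tilde g_u$ is at most a constant times \eqref{smoothpart}. Also
$$\int f|\tilde g-\tilde g_u|\lesssim|F|^{3/4}u^{1/2}Rm^{1/2}=|F|^{3/4}(mR\ell^2)^{1/2}.$$

Combining the two bounds,
$$\int f\psi h_G\lesssim|F|\bigl(|G|+\rho^{-\eps}\bigr)+|F|^{3/4}\min\bigl(m\ell^{1/6},mR\ell^2\bigr)^{1/2}.$$
Now $m\ell^{1/6}\leq\rho^{\eps-\alpha t-b/6}$ and $mR\ell^2=\rho^{2\eps-3b+1/2}$. There are $O(\log\rho)$ shells, and their total measure tends to zero as $\rho\to\infty$. Hence
$$\sum_R\int f\psi h_{G_R}\leq o(|F|)+C|F|^{3/4}\rho^{(3\eps-\Phi(\alpha,t_0))/2}.$$

Insert the three estimates into \eqref{lower} and \eqref{split}. The terms $|F|/16$ and $o(|F|)$ are absorbed by the left side, and the proposition follows. \qed

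\subsection{The proof of Theorem \ref{main}}

We first show that $M$ decays like a power. Apply Proposition \ref{decay} with $\alpha=0$, $t_0=0.49$ and $\eps$ small, noting that $\Phi(0,t_0)\geq1/600$. With $s=1/t_0<37/18$, we get
$$M(r^s)\leq C\bigl(M(r)^{37/18}+r^{-2c}\bigr)$$
for some $c>0$ and all large $r$. Choose $r_0$ so large that this holds for $r\geq r_0$, and that $M(r_0)<1$, $CM(r_0)^{37/18-s}\leq\frac12$ and $Cr_0^{-c}\leq\frac12$. Then choose $\alpha\in(0,c/s]$ with $M(r_0)\leq r_0^{-\alpha}$. If $r\geq r_0$ and $M(r)\leq r^{-\alpha}$, it follows that $M(r^s)\leq r^{-s\alpha}$. Since $M$ is monotone, induction gives $M(r)\leq r^{-\alpha/s}$ for all $r\geq r_0$.

Let $\alpha^*>0$ be the supremum of the $\alpha$ with $M(r)=O(r^{-\alpha})$. We claim that $\alpha^*\geq12$. For $0<\alpha<\alpha^*$, Proposition \ref{decay} with $t_0=\frac12$ gives
$$\alpha^*\geq\min\bigl(\tfrac{37}{36}\alpha,\ \alpha+\tfrac12,\ 2\Phi(\alpha,\tfrac12),\ 12\bigr).$$
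We will let $\alpha\to\alpha^*$. Since $\Phi(\cdot,\frac12)$ is continuous on $[0,1]$, it suffices to check that $\Phi(\alpha,\frac12)>\alpha/2$ for $0<\alpha\leq1$. With $e=\frac12-t\geq0$, we have
$$\alpha t+\frac b6-\frac\alpha2=\frac{\alpha-2e(7\alpha-1)}{12},\qquad3b-\frac12-\frac\alpha2=\frac{6e(1-\alpha)-(1-2\alpha)}2.$$
If both were nonpositive, then $\alpha>\frac17$ and
$$3\alpha(1-\alpha)\leq6e(1-\alpha)(7\alpha-1)\leq(1-2\alpha)(7\alpha-1).$$
This says that $11\alpha^2-6\alpha+1\leq0$, which is false for every real $\alpha$. The claim follows, and so $M(r)=O(r^{-11})$.

Finally, let $A$ be the symmetric difference of $E$ and $E+z$, where $0<|z|<1$. Then $|A|>0$, and $|A|\to0$ as $z\to0$. Both $E$ and $E+z$ satisfy \eqref{tiling} for $\theta\in\Theta$. So for almost every $(y,\theta)\in A\times\Theta$ there is a $\lambda\neq0$ with $y-\theta\lambda\in A$. Thus $\bar h_A\geq|\Theta|$ almost everywhere on $A$.

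Put $A_0=A\cap B(0,r)$ and $A_1=A\setminus A_0$, so that $|A_1|\lesssim r^{-11}$. Only $O(r^2)$ vectors $\lambda$ contribute to $\int_{A_0}\bar h_{A_0}$. By Fact \ref{improving} and scaling, each contributes $O(|A|^{4/3})$. Using \eqref{basic} for $A_1$, we obtain
$$|A|\lesssim|A_1|+\int_{A_0}\bar h_{A_0}+\int_{A_0}\bar h_{A_1}\lesssim r^2|A|^{4/3}+r^{-9}.$$
The choice $r=|A|^{-1/8}$ gives $|A|\lesssim|A|^{13/12}+|A|^{9/8}$. This fails when $z$ is small, and the theorem is proved. \qed

\section{The proof of the overlap estimate}\label{overlapsec}

We now prove Proposition \ref{overlap}. We may assume that $|G|>0$ and $\beta\leq k$. Put
$$L=\min\bigl((\beta^2/|G|)^{1/36},\sqrt\rho\bigr),\qquad K=L^{30}.$$
We must show that $\int_Uh_G\lesssim|G|/L$. By \eqref{basic} we may assume that $L$ is large.

Restrict $\M$ to $y\in U$ and $\gamma,\gamma^*\in\C(G)$. This measure is symmetric in $\gamma$ and $\gamma^*$, and its total mass is $\int_Uh_G^2\geq\beta\int_Uh_G$. So it suffices to bound that mass by $C\beta|G|/L$. Call a set of triples \emph{negligible} if its measure obeys this bound.

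For $\gamma\in\C(G)$, put
$$W(\gamma)=\sup\{u>0:\A_uG(\gamma)\geq\beta/L\},$$
with $W(\gamma)=0$ if there is no such $u$. Since $\A_uG\lesssim|G|/u$, we have $W\lesssim L|G|/\beta$. By continuity in $u$, the supremum is attained when it is positive.

\smallskip
\noindent\emph{Step 1: the triples with $w>W(\gamma)$ are negligible.} This follows from \eqref{pair} and Lemma \ref{transversal}, on letting $u$ decrease to $W(\gamma)$.

\smallskip
\noindent\emph{Step 2: the triples in which $\gamma$ is a peak are negligible.} Here $\gamma=(x,\lambda)$ is called a \emph{peak} if $W(x,\lambda+v)<W(x,\lambda)$ whenever $v\in\Lambda$, $10\leq|v|\leq L$ and $(x,\lambda+v)$ is a circle. If $(x,\lambda)$ and $(x,\lambda')$ are both peaks, then $|\lambda-\lambda'|<10$ or $|\lambda-\lambda'|>L$. So there are $O(|x|/L)$ peaks with center $x$, and the peaks have $\mu$-measure $O(|G|/L)$. The claim follows from \eqref{single}, since $h_G\leq2\beta$ on $U$.

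\smallskip
\noindent\emph{Step 3: the triples in which $\gamma$ is not a peak and $d\leq KW(\gamma)$ are negligible.} Fix $y$ and $\gamma^*$. For $s\in\R$, let $\phi(s)$ be the integral of $\bar h_G$ over the curve $2B\cap\{D_{\gamma^*}=s\}$. Then $\|\phi\|_1\lesssim|G|$. Let $\phi^{\#}$ be the Hardy--Littlewood maximal function of $\phi$.

Suppose that $\gamma=(x,\lambda)$ completes such a triple, and write $y=x+\theta\lambda$. There is a $v\in\Lambda$ with $10\leq|v|\leq L$ such that $\gamma'=(x,\lambda+v)$ is a circle and $u=W(\gamma')\geq d/K>0$. The circle $\gamma'$ is concentric with $\gamma$ and passes through $y+\theta v$. Put $s=D_{\gamma^*}(y+\theta v)$. Applying \eqref{close} at points of $2B$ and at $y+\theta v$, we find that
$$2B\cap\{|D_{\gamma'}|\leq u\}\subset\{|D_{\gamma^*}-s|\leq CKL^2u\}.$$
Since $\A_uG(\gamma')\geq\beta/L$, it follows that $\phi^{\#}(s)\gtrsim\beta/(KL^3)$. By the weak type inequality, $s$ lies in a set of measure $O(KL^3|G|/\beta)$ that depends only on $\gamma^*$.

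Next, $|D_\gamma(y+\theta v)|\leq2$, because $\gamma$ and $\gamma'$ both meet $B$. Also $KL^2u\lesssim L^{33}|G|/\beta\lesssim L^{-3}$. So \eqref{close} gives $|s|\leq3$. As $10\leq|v|\leq\sqrt\rho$, formula \eqref{distance} now gives $|n^*\cdot\theta v|\leq|v|/2$. On the set of $\theta$ where this holds, the map $\theta\mapsto D_{\gamma^*}(y+\theta v)$ is at most two-to-one, and its derivative is bounded away from zero.

There are $O(L^2)$ possible vectors $v$. Hence $\theta$ lies in a set of measure $O(KL^5|G|/\beta)$ that depends only on $y$ and $\gamma^*$. By \eqref{tiling}, almost every $(y,\theta)\in B\times\Theta$ gives at most $k$ circles. So the circles $\gamma$ in question have $\pi_y$-measure $O(KL^5|G|/\beta)$. Integrating over $y$ and $\gamma^*$ bounds the measure of our triples by
$$CL^{35}|G|^2/\beta\leq C\beta|G|/L.$$

\smallskip
\noindent\emph{Step 4: the remaining triples are negligible.} By symmetry, Steps 1--3 also apply with $\gamma^*$ in place of $\gamma$. So we are left with triples for which
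$$a^2/d\leq W(\gamma)<d/K\qquad\text{and}\qquad a^2/d\leq W(\gamma^*)<d/K.$$
In particular $a\leq K^{-1/2}d$, and so $\delta\geq d/2$. Classify these triples by powers of two $\Delta$ and $\ell$, with $\Delta\leq\delta<2\Delta$ and $\ell\Delta/2<a\leq\ell\Delta$. Then $\ell\lesssim L^{-15}$, and both circles belong to
$$\C_{\Delta,\ell}=\{\gamma\in\C(G):\ell^2\Delta/16\leq W(\gamma)\leq\Delta\}.$$
By Lemma \ref{tangent}, the class has measure $O(\ell^{1/12}\beta\mu(\C_{\Delta,\ell}))$. For fixed $\ell$, each circle lies in $O(\log(1/\ell))$ of these families. The total is therefore at most a constant times
$$\beta|G|\sum_{\ell\lesssim L^{-15}}\ell^{1/12}\log(1/\ell)\lesssim\beta|G|/L.$$
This completes the proof. \qed

\section{Example}\label{example}

We show that for every lattice $\Lambda$ there is a set $E$ of measure $D$ with $\Theta(E)$ uncountable. Let $\Lambda^*$ be the dual lattice. Call a finite set $S\subset\T$ \emph{independent} if the sum of the lattices $\theta\Lambda^*$, $\theta\in S$, is direct. Adjoining a new angle preserves independence, apart from countably many exceptions.

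The following step is the argument of \cite{Kol2}. Let $S$ be independent, and let $P$ be a measurable set whose translates by $\theta\Lambda$ are essentially disjoint for each $\theta\in S$. We claim that $P$ is contained in a set of measure $D$ that tiles with all these lattices.

By exhaustion we may assume that $P$ is maximal up to null sets. Suppose that $|P|<D$. The complements of the sets $P+\theta\Lambda$ are then periodic sets of positive density. The density of their intersection is the product of their densities. Indeed, the corresponding identity for trigonometric polynomials follows from independence, and it extends to bounded periodic functions by approximation in $L^{\#S}$. A subset of this intersection with positive measure and small diameter can be added to $P$, which contradicts maximality.

Now start with $S_1=\{1\}$ and a fundamental domain $E_1$ of $\Lambda$. Suppose that $S_j$ is independent and that $E_j$ tiles at level one for all $\theta\in S_j$. For each $\theta\in S_j$, adjoin a new angle $\theta'$ within $2^{-j}$ of $\theta$, keeping the resulting set $S_{j+1}$ independent.

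Remove from $E_j$ every point that is congruent to another point of $E_j$ modulo one of the new lattices. Periodizations depend continuously on the angle. So if each $\theta'$ is close enough to $\theta$, the removed set has measure at most $2^{-j}$. Extend what is left to a common tile $E_{j+1}$ for $S_{j+1}$. Then $\|\one_{E_{j+1}}-\one_{E_j}\|_1\leq2^{1-j}$.

The functions $\one_{E_j}$ converge in $L^1$ to some $\one_E$, and $\Theta(E)$ contains every $S_j$. Since $\Theta(E)$ is closed, it contains the closure of $\bigcup_jS_j$. This is a nonempty perfect set, so it is uncountable.

\appendix

\section{The proof of Lemma \ref{tangent}}

Put $m_i=\mu(\C_i)$. By Cauchy--Schwarz and \eqref{single},
$$\int_V\pi_y(\C_1)\pi_y(\C_2)\,dy\lesssim(\beta_1\beta_2m_1m_2)^{1/2}.$$
So we may assume that $\ell$ is small. Summing a geometric series, we may also replace $a\leq\ell\Delta$ by $\ell\Delta/2<a\leq\ell\Delta$. We write $\gamma_1,\gamma_2$ for the two circles. Note that $\Delta\lesssim1/\rho_0$, or there is nothing to prove.

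\smallskip
\noindent\emph{Normalization.} Describe a circle by its unit normal at the point nearest the origin, its signed distance to the origin and its signed curvature, up to a common change of sign. The two circles in each of our triples have parameters within $O(\Delta)$ of each other. Partition the parameter space into boxes of size $\Delta$. Each box interacts with $O(1)$ boxes. So by Cauchy--Schwarz we may assume that all the circles are within $O(\Delta)$ of a single one.

After a rotation, the circles are then graphs of functions $\varphi_0+\Delta z$ over $[-1,1]$, where $\varphi_0$ is fixed and $\|z\|_{C^3}\lesssim1$. If $t$ is the abscissa of $y$, then
$$z_1(t)=z_2(t),\qquad|z_1'(t)-z_2'(t)|\lesssim\ell,\qquad|z_1''(t)-z_2''(t)|\gtrsim1.$$

Let $\eps>0$ be a small constant with $1/\eps\in\Z$, to be fixed at the end. Constants depend on $\eps$ only where this is indicated. At the cost of a factor $O(\eps^{-4})$, we may restrict to triples with $|z_i''(t)-q_i|\leq\eps^2$ for two fixed numbers $q_1,q_2$. Then $q=q_1-q_2$ has modulus comparable to $1$.

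Let $\E>0$ be the measure of the resulting set of triples, and normalize it to a probability space. Put
$$J_1=\log(\beta_2m_1/\E),\qquad J_2=\log(\beta_1m_2/\E).$$
Our goal is to show that
\begin{equation}\label{goal}
J_1+J_2\geq\tfrac16\log(1/\ell)-O_\eps(1).
\end{equation}

Let $\Ent$ denote Shannon entropy, and let $\lfloor\cdot\rfloor_r$ denote rounding down to a multiple of $r$. Put $r_n=\eps^n$ and $t_n=\lfloor t\rfloor_{r_n}$. By \eqref{single}, the law of $(t,\gamma_1)$ is at most $C\beta_2\E^{-1}\,dt\,d\mu$, and similarly for $(t,\gamma_2)$. Jensen's inequality then gives
\begin{equation}\label{time}
\Ent(t_n\mid\gamma_i)\geq\log(1/r_n)-J_i-O(1).
\end{equation}

Let $p$ be the largest integer with $r_{p+1}\geq\ell$; we may assume that $p\geq3$. For $n\leq p$, put
$$X_n=\bigl(t_n,\ \lfloor z_1(t_n)\rfloor_{r_n^2},\ \lfloor z_1'(t_n)\rfloor_{r_n}\bigr).$$
By Taylor's formula, $X_n$ is determined up to $O(1)$ choices by $(\gamma_i,t_n)$, for either value of $i$. For $n<p$, it is also determined up to $O(1)$ choices by $X_{n+1}$. We estimate $\Ent(X_p)$ from both sides.

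\smallskip
\noindent\emph{The upper bound.} For each value $\xi$ of $X_p$, let $m_i(\xi)$ be the measure of the set of circles in $\C_i$ that are compatible with $\xi$ in the sense just described. Then $\sum_\xi m_i(\xi)\lesssim m_i/r_p\leq m_i/\ell$. By \eqref{pair},
$$\mathbb P(X_p=\xi)\lesssim\frac{m_1(\xi)m_2(\xi)}{\E\ell\Delta}.$$
The points $y$ lie in a set of area $O(\Delta)$, so $\E\lesssim\beta_1\beta_2\Delta$. The inequalities of Jensen and Cauchy--Schwarz now give
\begin{equation}\label{upper}
\Ent(X_p)\leq2\log\sum_\xi\mathbb P(X_p=\xi)^{1/2}\leq3\log(1/\ell)+J_1+J_2+O(1).
\end{equation}

\smallskip
\noindent\emph{One scale.} Fix $2\leq n<p$ and condition on $X_n=(t_n,c_0,c_1)$. Put $r=r_n$, $\tau=(t-t_n)/r$, and
$$\tilde z_i(s)=r^{-2}\bigl(z_i(t_n+rs)-c_0-c_1rs\bigr).$$
Since $r\leq\eps^2$, we have $\tilde z_i''=q_i+O(\eps^2)$ on $[0,\tau]$. Let $Y_i$ be the bounded vector $(\tilde z_i(0),\tilde z_i'(0))$, rounded to the grid $\eps^2\Z^2$. Given $X_n$, it is a function of $\gamma_i$. Since $\ell\leq\eps^2r$, we have
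\begin{equation}\label{parabola}
Y_1-Y_2=q\,(\tau^2/2,-\tau)+O(\eps^2).
\end{equation}

Apply Fact \ref{improving} to step functions. For $f_1,f_2\geq0$ on the grid, it gives
$$\sum f_1(\xi_1)f_2(\xi_2)\lesssim\eps^{-2/3}\Bigl(\sum f_1^{3/2}\Bigr)^{2/3}\Bigl(\sum f_2^{3/2}\Bigr)^{2/3},$$
where the first sum is over the pairs whose difference is within $O(\eps^2)$ of the parabolic arc in \eqref{parabola}. Take $f_i$ to be the law of $Y_i$ raised to the power $2/3$, and use Jensen's inequality. With $S=\Ent(Y_1,Y_2\mid X_n)$, we get
$$3S\leq2\Ent(Y_1\mid X_n)+2\Ent(Y_2\mid X_n)+2\log(1/\eps)+O(1).$$

By \eqref{parabola}, the pair $(Y_1,Y_2)$ determines $t_{n+2}$ up to $O(1)$ choices. Hence, for $i=1,2$,
$$S\geq\Ent(Y_i\mid X_n)+\Ent(t_{n+2}\mid\gamma_i,t_n)-O(1).$$
The last two inequalities give
$$S\geq2\sum_{i=1}^2\Ent(t_{n+2}\mid\gamma_i,t_n)-2\log(1/\eps)-O(1).$$

Given $X_n$ and $X_{n+1}$, there are $O(1/\eps)$ choices for $t_{n+2}$, and $O(1/\eps)$ choices for the second coordinate of $Y_1$. These data determine $(Y_1,Y_2)$ up to $O(1)$ choices, by Taylor's formula and \eqref{parabola}. Therefore
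\begin{equation}\label{step}
\Ent(X_{n+1}\mid X_n)\geq2\sum_{i=1}^2\Ent(t_{n+2}\mid\gamma_i,t_n)-4\log(1/\eps)-O(1).
\end{equation}

\smallskip
\noindent\emph{The lower bound.} We sum \eqref{step} over $2\leq n<p$. The conditional entropies of $t$ telescope, and \eqref{time} gives
$$\sum_{n=2}^{p-1}\Ent(t_{n+2}\mid\gamma_i,t_n)\geq2\log(1/\ell)-2J_i-O_\eps(1).$$
Also $\Ent(X_{n+1})\geq\Ent(X_n)+\Ent(X_{n+1}\mid X_n)-O(1)$, and $p\log(1/\eps)\leq\log(1/\ell)$. Thus
$$\Ent(X_p)\geq4\log(1/\ell)-4(J_1+J_2)-Cp-O_\eps(1).$$
Fix $\eps$ so small that $Cp\leq\frac16\log(1/\ell)$. Comparing with \eqref{upper} gives \eqref{goal}, and the lemma follows. \qed

\end{document}
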